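\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Alg}{\mathbb A}
\newcommand{\Hyp}{\mathbb H^3}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\def\eproof{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Length sets and Wolpert's theorem for Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a generic convex cocompact hyperbolic 3-manifold of infinite volume is determined up to isometry by the set of lengths of its closed geodesics. The result holds in every quasiconformal deformation space. It requires no marking, no multiplicities and no rotation angles, and the manifold is compared with convex cocompact manifolds of all topological types. As a consequence, a generic convex cocompact hyperbolic 3-manifold of infinite volume is determined by the resonances of its Laplacian.
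\end{abstract}

\section{Statement of results}

Let $N=\Hyp/\Gamma$ be an orientable convex cocompact hyperbolic 3-manifold. Its {\em length set} $L(N)=L(\Gamma)\subset\R$ is the set of translation lengths of the non-trivial elements of $\Gamma$. This set does not record which geodesic has a given length, how many geodesics have that length, or their rotation angles.

Let $G$ be a non-elementary torsion-free convex cocompact Kleinian group with non-empty domain of discontinuity. Its {\em quasiconformal deformation space} $QC(G)$ is a connected complex manifold of dimension $d\geq 3$. Examples are Schottky space, quasifuchsian space, and the space of convex cocompact structures on an acylindrical manifold. A point $X\in QC(G)$ gives a Kleinian group $\Gamma_X$ and a manifold $N_X=\Hyp/\Gamma_X$.

We call $X$ {\em generic} if the traces of $\Gamma_X$ and their complex conjugates generate a field of transcendence degree $2d$, which is the largest possible. The other points lie in a countable union of proper real-analytic subsets of $QC(G)$ (lemma \ref{generic}). Thus the generic points form a residual set of full measure.

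Wolpert \cite{Wol79} proved that a generic closed hyperbolic surface is determined by its length spectrum. We settle the corresponding problem for convex cocompact 3-manifolds of infinite volume.

\medskip
\noindent{\bf Main Theorem}
{\em Let $X\in QC(G)$ be generic and let $N'$ be any orientable convex cocompact hyperbolic 3-manifold. If $L(N')=L(N_X)$, then $N'$ is isometric to $N_X$.}
\medskip

The isometry may reverse orientation. We do not assume that the two manifolds are homotopy equivalent.

The difficulty is that equal length sets give no natural correspondence between the two groups. We obtain one by applying an automorphism $\sigma$ of the field $\C$ which carries $X$ to a point where some geodesic is very short. The ratio of the lengths of $\gamma$ and $\sigma\gamma$ is then largest on a finite set of closed geodesics, and this property passes to the second group. It forces the lengths of certain families $a_1^{n_1}\cdots a_k^{n_k}\gamma_0$ in one group to be realized by families of the same form in the other. Laurent's theorem on exponential equations turns these coincidences into an identity of trace polynomials, and the identity yields a conjugacy.

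The main theorem also solves the inverse resonance problem for generic manifolds.

\begin{theorem}\label{resonances}
Let $X\in QC(G)$ be generic. An orientable convex cocompact hyperbolic 3-manifold which has the same resonances as $N_X$, counted with multiplicity, is isometric to $N_X$.
\end{theorem}

\subsection{Background}

Vign\'eras \cite{Vig80} and Sunada \cite{Sun85} constructed isospectral hyperbolic manifolds which are not isometric. Brooks, Gornet and Perry \cite{BGP00} constructed non-isometric Schottky manifolds with the same scattering poles. Leininger, McReynolds, Neumann and Reid \cite{LMNR07} showed that the length set of a closed hyperbolic manifold does not even determine its volume. So some points must be excluded from the main theorem.

In the positive direction, Courtois and Kim \cite{CK16} proved that only finitely many convex cocompact 3-manifolds of a given homotopy type, without a handlebody factor, share a length spectrum with multiplicities. Bridgeman and Canary \cite{BC17} proved rigidity theorems for the {\em marked} lengths of simple curves. For surfaces, Baik, Choi and Kim \cite{BCK} proved a version of Wolpert's theorem for simple geodesics, and Battista, Le Quellec and Souto \cite{BLS26} have recently revisited Wolpert's theorem and given variations on it.

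We make no claim of priority for surface groups when multiplicities are given. What is new here, to our knowledge, is generic rigidity in an arbitrary deformation space, and from the length set alone. In one respect Wolpert's theorem says more than ours: his exceptional set is closed, and we do not prove this.

Several of our techniques have earlier sources.
\begin{itemize}
\item Bridgeman \cite{Bri10} read off matrix entries from the expansion of the length of $A^nB$, in order to find the degenerate vectors of the pressure form on quasifuchsian space. Lemma \ref{cluster} and theorem \ref{polynomial} use this technique for products of several powers.
\item The use of Galois theory to recover a trace from a real length comes from the work on arithmetic manifolds of Chinburg, Hamilton, Long and Reid \cite{CHLR08} and Prasad and Rapinchuk \cite{PR09}. The reduction modulo $p$ in lemma \ref{goodcosets} follows Long and Reid \cite{LR98}.
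\item Extremal ratios of lengths were studied by Thurston \cite{Thu86}.
\item Laurent's theorem was applied to products of cyclic subgroups by Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ22}.
\end{itemize}

\section{Kleinian groups and their deformations}

\subsection{Kleinian groups}

Unless we say otherwise, a {\em convex cocompact group} is a non-elementary torsion-free convex cocompact subgroup of $PSL(2,\C)$. Such a group lifts to $SL(2,\C)$ \cite{Cul86}, and we fix a lift when we take traces. For $g\in SL(2,\C)$ let $\lambda(g)$ be an eigenvalue of largest modulus. The translation length of $g$ is $\ell(g)=2\log|\lambda(g)|$. We fix a basepoint $o\in\Hyp$.

Every non-trivial element of a convex cocompact group is loxodromic. Two axes are either equal or have no common endpoint, and the stabilizer of an axis is infinite cyclic. The group is word hyperbolic and its orbit map is a quasi-isometric embedding.

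A bar always denotes complex conjugation, and $\Alg\subset\C$ is the field of algebraic numbers. Automorphisms of the field $\C$ act on matrices entry by entry. The manifold $\Hyp/\overline\Gamma$ is the mirror image of $\Hyp/\Gamma$.

\subsection{Deformation spaces}

Let $G$ be convex cocompact, for the moment possibly with torsion, and let $\Omega\neq\emptyset$ be its domain of discontinuity. The space $QC(G)$ consists of the conjugacy classes of representations of $G$ induced by quasiconformal maps. By Ahlfors--Bers theory and Marden's stability theorem, it is an open subset of the $PSL(2,\C)$-character variety, and a connected complex manifold of the same dimension as the Teichm\"uller space $T(\Omega/G)$ (see \cite{Mar74} and \cite[chapter 8]{Kap01}).

The smallest subvariety defined over $\Alg$ which contains a given character has dimension equal to the transcendence degree of its field of traces. Therefore
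\begin{equation}\label{trdeg}
\operatorname{trdeg}\Alg(\tr g: g\in G)\leq\dim_\C T(\Omega/G).
\end{equation}

From now on $G$ is torsion-free. A sequence of discrete faithful representations converges {\em strongly} if it converges algebraically and the images converge geometrically to the image of the limit. We use the following known facts about pinching.

\begin{theorem}\label{pinch}
There is a sequence $\rho_n$ in $QC(G)$ converging strongly to a discrete faithful representation $\rho_\infty$ whose image is geometrically finite and contains a parabolic. For any such sequence and any small $\mu>0$, the $\mu$-thick parts of the convex cores of $\Hyp/\rho_n(G)$ stay within a bounded distance of the image of $o$.
\end{theorem}

For the existence of $\rho_\infty$ see Ohshika \cite{Ohs98}, and for its strong approximation see Abikoff \cite{Abi77} and \cite[section 5]{BBES03}. The last assertion follows from \cite[theorem 4.1]{McM99}; see also \cite[proposition 6.1]{MS13}.

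\subsection{Generic points}

Let $K_X\subset\C$ be the algebraic closure of the field generated by the traces of $\Gamma_X$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item The points which are not generic lie in a countable union of proper real-analytic subsets of $QC(G)$.
\item If $X$ is generic, then $K_X$ has transcendence degree $d$ and $K_X\cap\overline{K_X}=\Alg$.
\item If $X$ and $Y$ are generic, then $\sigma X=Y$ for some $\sigma\in\Aut(\C/\Alg)$.
\end{enumerate}
\end{lemma}

\pf The Zariski closure $V$ of $QC(G)$ is an irreducible component of the character variety. It is defined over $\Alg$ and has dimension $d$. Squares of traces separate characters, so some $d$ of them, $t=(t_1,\ldots,t_d)$, are local coordinates at a point of $QC(G)$. For each non-zero polynomial $P$ over $\Alg$, the real-analytic function $P(t,\bar t)$ is then not identically zero. A point at which none of these functions vanishes is generic. This proves (1).

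By (\ref{trdeg}), both $K_X$ and $\overline{K_X}$ have transcendence degree at most $d$. If together they generate a field of transcendence degree $2d$, then both have transcendence degree $d$ and they share no transcendental element. This proves (2).

By (2), evaluation at $X$ and evaluation at $Y$ are embeddings of the function field $\Alg(V)$ in $\C$. Any two such embeddings differ by an automorphism of $\C$, which proves (3).
\eproof

\noindent{\bf Convention:} We fix a generic $X$ and write $\Gamma=\Gamma_X$ and $K=K_X$. We identify $G$ with $\Gamma$ by the marking. We also fix a convex cocompact group $\Gamma'$ with $L(\Gamma')=L(\Gamma)$. Nothing is lost by taking $\Gamma'$ non-elementary, since $L(\Gamma)$ is not contained in a cyclic subgroup of $\R$ (lemma \ref{cluster}). We call $\gamma\in\Gamma$ and $\gamma'\in\Gamma'$ {\em partners} if $\ell(\gamma)=\ell(\gamma')$. Every element of either group has a partner in the other.

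\section{Lengths and traces}

Let $F\subset\C$ be a finitely generated field, closed under complex conjugation, which contains the matrix entries of $\Gamma$ and $\Gamma'$. For $g\in SL(2,F)$ put
$$\Delta(g)=|\tr^2g-4|^2\in F.$$
We call $g$ {\em good} if $\Delta(g)$ is not a square in $F$. If $g$ is good then $\tr^2g$ is not real, so $g$ is loxodromic. The quotient $(\tr^2g^n-4)/(\tr^2g-4)$ is the square of an integer polynomial in $\tr g$. Hence the non-trivial powers of a good element are good.

\begin{lemma}\label{goodtrace}
Let $g,g'\in SL(2,F)$ with $g$ good and $\ell(g')=\ell(g)$. Then $\tr g'=\pm\tr g$ or $\tr g'=\pm\overline{\tr g}$. In particular $g'$ is good.
\end{lemma}

\pf Write $t=\tr g$ and $\lambda(g)^2=e^{\ell+i\theta}$. The numbers $2\cosh\ell$ and $2\cos\theta$ are the roots of
$$x^2-|t|^2x+(t^2+\bar t^{\,2}-4)\in F[x].$$
The discriminant is $\Delta(g)$, so this is the minimal polynomial of $2\cosh\ell$ over $F$. It therefore equals the corresponding polynomial for $g'$. Thus $\tr^2g'$ and $\tr^2g$ have the same modulus and the same real part.
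\eproof

A {\em good coset} in $\Gamma$ or $\Gamma'$ is a coset of a normal subgroup of finite index which consists of good elements.

\begin{lemma}\label{goodcosets}
In each of $\Gamma$ and $\Gamma'$, every coset of a subgroup of finite index contains a good coset.
\end{lemma}

\pf Let $H$ be one of the two groups, and suppose that it has an element $a$ with $\tr^2a^n\notin\R$ for all $n\geq1$. Let $H_1\gamma$ be the given coset. We may assume that $H_1$ is normal and that $a\in H_1$. Since $H_1$ contains a non-abelian free group, it contains a non-trivial element of the form
$$w=\big[[x_1^{60},x_2^{60}],[x_3^{60},x_4^{60}]\big],\qquad x_i\in H_1.$$
Choose a finitely generated integrally closed ring $R$ with fraction field $F$, containing the entries of $H$ and $\overline H$, in which $\Delta(w)$ and $\tr^2a-\overline{\tr^2a}$ are units. By specializing to a number field and reducing at a prime of degree one, we obtain a homomorphism $\phi:R\to\Fp$ for some prime $p\geq5$. Define
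$$\psi:H\to PSL(2,\Fp)\times PSL(2,\Fp),\qquad \psi(g)=(\phi(g),\phi(\bar g)).$$

By Dickson's classification, a proper subgroup of $PSL(2,\Fp)$ is metabelian or has exponent dividing $60$. Both components of $\psi(w)$ are non-trivial, so $\psi(H_1)$ projects onto both factors. As the factors are simple, $\psi(H_1)$ is the whole product or the graph of an automorphism. Automorphisms of $PSL(2,\Fp)$ come from $PGL(2,\Fp)$ and preserve $\tr^2$, so the element $a$ rules out a graph.

We can therefore choose $\gamma_0\in H_1\gamma$ so that $\tr^2-4$ is a non-zero square on the first component of $\psi(\gamma_0)$ and a non-square on the second. For $g\in(H_1\cap\ker\psi)\gamma_0$, the element $\phi(\Delta(g))$ is not a square in $\Fp$. Since $R$ is integrally closed, $g$ is good.

It remains to find $a$. In $\Gamma$ take any element with transcendental trace. Then $\tr^2a^n$ lies in $K\setminus\Alg$, so it is not real. Thus the lemma holds for $\Gamma$. In $\Gamma'$ take a partner of a good element of $\Gamma$.
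\eproof

\begin{theorem}\label{galois}
After replacing $\Gamma'$ by $\overline{\Gamma'}$ if necessary, all traces of $\Gamma'$ lie in $K$. Then any partners $\gamma,\gamma'$ satisfy
$$\ell(\sigma\gamma)=\ell(\sigma\gamma')\quad\mbox{for all }\sigma\in\Aut(\C/\Alg).$$
\end{theorem}

\pf Let $H\gamma_0$ be a good coset in $\Gamma'$. By lemma \ref{goodtrace}, the trace of each of its elements lies in $K\cup\overline K$.

Suppose that there are $g_1,g_2\in\Gamma'$ with $\tr g_1\notin K$ and $\tr g_2\notin\overline K$. Choose $\alpha_1\in\Aut(\C/K)$ and $\alpha_2\in\Aut(\C/\overline K)$ with $\alpha_i\lambda(g_i)=2\lambda(g_i)$. Then $\alpha_i$ moves $\tr g_i^n$ for every $n\geq1$.

Replace $H$ by a subgroup of finite index for which the Zariski closure of $\{(h,\alpha_1h,\alpha_2h):h\in H\}$ in $SL(2,\C)^3$ is connected, and so irreducible. The two functions $\tr(h\gamma_0)-\alpha_i\tr(h\gamma_0)$ extend to regular functions on this closure, and their product is zero. So for one value of $i$, the automorphism $\alpha_i$ fixes the trace of every element of $H\gamma_0$. By the identity
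$$\tr h\,\tr\gamma_0=\tr(h\gamma_0)+\tr(h^{-1}\gamma_0)$$
it fixes the trace of every element of $H$. But $H$ contains a non-trivial power of $g_i$. This contradiction proves the first statement.

If $\gamma,\gamma'$ are partners, then $\zeta=\lambda(\gamma')/\lambda(\gamma)$ lies in $K$ and has modulus one. Thus $\zeta=1/\bar\zeta\in K\cap\overline K=\Alg$. It follows that $|\sigma\lambda(\gamma')|=|\zeta\,\sigma\lambda(\gamma)|=|\sigma\lambda(\gamma)|$.
\eproof

From now on we assume that the traces of $\Gamma'$ lie in $K$.

\section{Pinching and the defect function}

\begin{theorem}\label{gap}
There are $\sigma\in\Aut(\C/\Alg)$, $C>1$ and $\eta>0$ such that the {\em defect}
$$D(\gamma)=C\ell(\sigma\gamma)-\ell(\gamma)$$
has the following properties on each of $\Gamma$ and $\Gamma'$.
\begin{enumerate}
\item Every element has $D(\gamma)=0$ or $D(\gamma)\geq\eta$.
\item Some non-trivial element has defect zero.
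\item The lengths of the elements of defect zero lie in a finite union of cyclic subgroups of $\R$.
\end{enumerate}
\end{theorem}

\pf Partners have the same defect by theorem \ref{galois}, so we need only treat $\Gamma$.

Take $\rho_n\to\rho_\infty$ as in theorem \ref{pinch}. Generic points are dense and convergence inside $QC(G)$ is strong, so we may assume that each $\rho_n$ is generic. Write $\ell_n(\gamma)=\ell(\rho_n(\gamma))$. The maximal parabolic subgroups of the limit are cyclic. Let $\langle c_1\rangle,\ldots,\langle c_r\rangle$ represent their conjugacy classes. Then $\ell_n(c_j)\to0$.

\medskip
\noindent{\bf Claim.} {\em There are a finite set $S\subset\Gamma$ and a constant $A$ with the following property for all large $n$. Any $\gamma$ which is not conjugate into one of the $\langle c_j\rangle$ is conjugate to a product of $m\geq1$ factors, each in $S$ or of the form $c_j^k$, with}
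\begin{equation}\label{word}
\sum|k|\,\ell_n(c_j)+\frac mA\leq\ell_n(\gamma).
\end{equation}
Here the sum is over the factors of the second kind.
\medskip

To prove the claim, let $\Gamma$ act on $\Hyp$ by $\rho_n$. Fix a small $\mu$, less than the Margulis constant and less than the length of every closed geodesic of the limit. The $\mu$-thin part lifts to a union of convex tubes about axes. Distinct tubes are at distance at least some $\epsilon\in(0,\mu)$ depending only on $\mu$. By theorem \ref{pinch} there is an $R$ such that every thick point of the convex hull is within $R$ of the orbit of $o$. By strong convergence there is a finite set $S$ which, for large $n$, contains every element moving $o$ by at most $2R+\mu+1$.

Suppose a tube has a boundary point within $R$ of $o$. Then its stabilizer contains a non-trivial element of $S$ of length at most $\mu$. For large $n$ such an element is parabolic in the limit. So the tube is $tU_j$, where $U_j$ is the tube of $c_j$ and $t$ belongs to a fixed finite set. We add these elements $t$ and their inverses to $S$. The radius of $U_j$ tends to infinity with $n$, since $\ell_n(c_j)\to0$ (see \cite{BM82}).

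Let $\theta$ be the length of the thick part of the closed geodesic of $\gamma$. Then $\theta\geq\epsilon$, and the geodesic crosses a tube at most $\theta/\epsilon$ times. Cut a period of the axis at thick points $x_0,\ldots,x_q=\gamma x_0$, so that each piece is either a complete crossing of a tube or has length at most $1$. We can do this with $q\leq A_0\theta$, where $A_0$ depends only on $\epsilon$. Choose $h_i\in\Gamma$ with $d(x_i,h_io)\leq R$ and $h_q=\gamma h_0$. Then $\gamma$ is conjugate to the product of the elements $h_{i-1}^{-1}h_i$.

For a piece of length at most $1$, this element lies in $S$. For a crossing of a tube $U$ we have $U=h_{i-1}tU_j=h_it'U_j$, and so
$$h_{i-1}^{-1}h_i=t\,c_j^k\,t'^{-1}$$
for some $k$. The points $h_{i-1}to$ and $h_it'o=h_{i-1}tc_j^ko$ project to points at distance $|k|\ell_n(c_j)$ on the axis of $U$. They lie within a bounded distance of $x_{i-1}$ and $x_i$, which are on $\partial U$. Projection to the axis does not increase distance, and at distance $s$ from the axis it contracts by a factor of at least $\cosh s$. So for large $n$
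$$|k|\,\ell_n(c_j)\leq d(x_{i-1},x_i)+\epsilon/2.$$
Summing over the crossings gives $\sum|k|\ell_n(c_j)\leq\ell_n(\gamma)-\theta/2$. As $m\leq3A_0\theta$, the claim holds with $A=6A_0$.

\medskip
We now measure the same product in $\Gamma$ itself. By the triangle inequality there is a constant $A'$, independent of $n$ and $\gamma$, with
$$\ell(\gamma)\leq\sum|k|\,\ell(c_j)+A'm.$$
The number $C=\max_j\ell(c_j)/\ell_n(c_j)$ tends to infinity with $n$. Fix a large $n$ for which $C>1$ and $C/A\geq A'+1$. By lemma \ref{generic} there is a $\sigma$ with $\ell(\sigma\gamma)=\ell_n(\gamma)$ for all $\gamma\in\Gamma$.

If $\gamma$ is not conjugate into any $\langle c_j\rangle$, then (\ref{word}) gives $D(\gamma)\geq m(C/A-A')\geq1$. Also $D(c_j^k)=|k|D(c_j)\geq0$, and $D(c_j)=0$ for at least one $j$. The three properties follow.
\eproof

We fix $\sigma$, $C$ and $\eta$ for the rest of the paper.

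\section{Elements of bounded defect}

In this section we show that the three properties in theorem \ref{gap} restrict the form of an element of bounded defect.

\begin{lemma}\label{cluster}
Let $u,v$ be non-commuting elements of a convex cocompact group. Then the lengths of the elements $u^nvu^mv$, $n,m\geq1$, do not lie in a finite union of cyclic subgroups of $\R$.
\end{lemma}

\pf Conjugate so that
$$u=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad v=\begin{pmatrix}a&b\\c&f\end{pmatrix},\qquad|\lambda|>1.$$
The axis of $u$ has no endpoint in common with its image under $v$, so $abcf\neq0$. We have
$$\tr(u^nvu^mv)=a^2\lambda^{n+m}+bc(\lambda^{n-m}+\lambda^{m-n})+f^2\lambda^{-n-m}.$$
Put $r_n=|a^2+bc\lambda^{-2n}|$. For each fixed large $n$, as $M\to\infty$,
\begin{equation}\label{expansion}
\ell(u^nvu^{M-n}v)=M\ell(u)+2\log r_n+o(1).
\end{equation}

The sequence $r_n$ tends to $|a|^2$. If it were eventually constant, then $x_n=\operatorname{Re}(a^2\lambda^{2n}/bc)$ would equal $-1/2$ for all large $n$. The recurrence $x_{n+2}-2\operatorname{Re}(\lambda^2)x_{n+1}+|\lambda|^4x_n=0$ would then give $|\lambda^2-1|^2=0$, which is false. So $r_n$ takes infinitely many values. By (\ref{expansion}) there are intervals of length one containing arbitrarily many distinct lengths. This cannot happen in a finite union of cyclic groups.
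\eproof

\begin{theorem}\label{bounded}
Let $H$ be $\Gamma$ or $\Gamma'$, with a fixed finite symmetric generating set. There is a finite set ${\cal C}\subset H\setminus\{1\}$ with the following property. For every $B$ there is an $m$ such that each $\gamma\in H$ with $D(\gamma)\leq B$ is conjugate to a product of at most $m$ factors, each a generator or a power of an element of $\cal C$.
\end{theorem}

\pf {\bf Step 1: Displacements.} Put
$$\Phi(g)=C\,d(o,(\sigma g)o)-d(o,go).$$
Since $H$ is irreducible, it contains a basis $s_1,\ldots,s_4$ of the $2\times2$ matrices. So $\|g\|$ is at most a constant times $\max_i|\tr(gs_i)|$. For a suitable $i$, the inequality $D\geq0$ gives
$$d(o,go)\leq\ell(gs_i)+O(1)\leq C\ell(\sigma(gs_i))+O(1)\leq C\,d(o,(\sigma g)o)+O(1).$$
Thus $\Phi$ is bounded below on $H$. In particular $g\mapsto(\sigma g)o$ is also a quasi-isometric embedding, and $\sigma H$ is convex cocompact.

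By stability of quasigeodesics, $\Phi(g_1g_2g_3)=\sum\Phi(g_i)+O(1)$ whenever $g_1g_2g_3$ is a geodesic word. As $\Phi$ is bounded below, every subword $g_2$ of a geodesic word $g$ satisfies
\begin{equation}\label{subword}
\Phi(g_2)\leq\Phi(g)+O(1).
\end{equation}
If the two fixed points of $g$ in the boundary of $H$ are a definite distance apart, then the axes of $g$ and $\sigma g$ both pass near $o$, and $D(g)=\Phi(g)+O(1)$. Every non-trivial element has a conjugate of this kind.

\medskip
\noindent{\bf Step 2: A finite graph.} For a large $n$ we form a directed graph. Its vertices are the geodesic words of length $2n$. Each geodesic word of length $2n+1$ gives an edge from its first $2n$ letters to its last $2n$ letters, labelled by its middle letter. A walk spells a word, and so represents an element of $H$.

A bi-infinite walk spells a local geodesic, which is a quasigeodesic with constants independent of $n$. We position it to pass through the identity at time zero. Its two endpoints are then a definite distance apart. Two walks which are at the same vertex at time zero agree for $n$ letters in each direction. So their forward endpoints are close, as are their backward endpoints, uniformly as $n\to\infty$. This holds in the limit sets of both $H$ and $\sigma H$.

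Let $u,v$ be closed walks at one vertex. Write $g^+$ and $g^-$ for the attracting and repelling fixed points of $g$, and put $p=v^{-1}(u^-)$. In the chordal metric,
$$\ell(uv)-\ell(u)-\ell(v)=2\log\frac{|(uv)^+-p|\,|v^+-u^-|}{|v^+-p|\,|(uv)^+-u^-|}.$$
To check this, move $u^-$ to $\infty$. Then $|u'|=e^{-\ell(u)}$ everywhere, and $|v'(z)|$ is proportional to $|z-p|^{-2}$, or is constant if $p=\infty$. Now apply the chain rule at $(uv)^+$.

The points $(uv)^+$ and $v^+$ are forward endpoints of walks from the given vertex. The points $u^-$ and $p$ are the backward endpoints of $\cdots uuu$ and $\cdots uuv$. So the cross-ratio tends to $1$ uniformly as $n\to\infty$, and the same is true in $\sigma H$. We fix $n$ so large that
\begin{equation}\label{additive}
|D(uv)-D(u)-D(v)|\leq\eta/4
\end{equation}
for all closed walks $u,v$ at a common vertex.

\medskip
\noindent{\bf Step 3: Walks of defect zero.} By (\ref{additive}) and property (1) of theorem \ref{gap}, the closed walks of defect zero at a vertex $x$ form a semigroup. By property (3) and lemma \ref{cluster}, the elements they represent commute. These elements therefore lie in one cyclic group $\langle c_x\rangle$. Let $\cal C$ be the set of the $c_x$, for those vertices $x$ at which such walks exist.

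\medskip
\noindent{\bf Step 4: Induction.} Let $D(\gamma)\leq B$. By step 1, $\gamma$ is conjugate to a geodesic word $g$ with $\Phi(g)\leq B+O(1)$. Apart from its first and last $n$ letters, $g$ is spelled by a walk. By (\ref{subword}), every closed subwalk has defect at most a constant $B'$ depending only on $B$.

We show by induction on $q$ that a subwalk visiting at most $q$ distinct vertices represents a product of at most $m_q$ allowed factors, where $m_q$ depends only on $q$ and $B$. We start with $m_0=0$.

Let the subwalk begin at $x$. After its last visit to $x$, it consists of at most one edge and a walk avoiding $x$. This part needs at most $m_{q-1}+1$ factors. The part up to the last visit is a closed walk $w$, which we cut at each visit to $x$. Each piece needs at most $m_{q-1}+2$ factors. Let $b$ be the number of pieces of positive defect. Merge each maximal run of the remaining pieces into a single piece, which has defect zero and is a power of $c_x$. There are now at most $2b+1$ pieces, so (\ref{additive}) gives
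$$B'\geq D(w)\geq b\eta-2b\cdot\eta/4.$$
Thus $b\leq2B'/\eta$, which bounds the number of factors.
\eproof

\section{Trace polynomials}

For an oriented geodesic $A$ in $\Hyp$ and $x\in\C^*$, let $T_A(x)\in SL(2,\C)$ have eigenvalue $x$ on the line given by the forward endpoint of $A$, and $x^{-1}$ on the line given by the backward endpoint.

A {\em cycle} $(A_1,\ldots,A_m;g)$ consists of oriented geodesics $A_j$ and an element $g\in SL(2,\C)$ such that $A_j$ and $A_{j+1}$ have no common endpoint for $1\leq j\leq m$. Here $A_{m+1}=gA_1$.

Let $Z(x)=\operatorname{diag}(x,x^{-1})$. Write $T_{A_j}(x)=E_jZ(x)E_j^{-1}$, with $E_j\in SL(2,\C)$ and $E_{m+1}=gE_1$. The cycle condition says that no entry of any $B_j=E_j^{-1}E_{j+1}$ is zero. Indexing rows and columns by $\pm1$, and putting $\epsilon_{m+1}=\epsilon_1$, we have
\begin{equation}\label{tracesum}
\begin{split}
\tr\big(T_{A_1}(y_1)\cdots T_{A_m}(y_m)g\big)&=\tr\big(Z(y_1)B_1\cdots Z(y_m)B_m\big)\\
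&=\sum_{\epsilon\in\{\pm1\}^m}\ \prod_{j=1}^mB_j(\epsilon_j,\epsilon_{j+1})\,y_j^{\epsilon_j}.
\end{split}
\end{equation}

\begin{lemma}\label{irreducible}
Let $B_0,\ldots,B_n\in SL(2,\C)$ have no zero entries, and let $e\geq1$ and $n\geq2$. Then each entry of $B_0Z(x_1^e)B_1\cdots Z(x_n^e)B_n$ is irreducible in $\C[x_1^{\pm1},\ldots,x_n^{\pm1}]$.
\end{lemma}

\pf For $n=1$ an entry has the form $\alpha x_1^e+\beta x_1^{-e}$ with $\alpha\beta\neq0$. This is square-free and is not a unit.

For $n\geq2$ an entry has the form $\alpha x_1^eP+\beta x_1^{-e}Q$, where $P,Q$ form a column of $B_1Z(x_2^e)\cdots B_n$. That matrix has determinant one, so $P$ and $Q$ are coprime. By induction $Q$ has a prime factor of multiplicity one. Eisenstein's criterion and Gauss's lemma show that $\alpha Px_1^{2e}+\beta Q$ is irreducible.
\eproof

\begin{theorem}\label{polynomial}
Let $(A_1,\ldots,A_k;g)$ and $(A'_1,\ldots,A'_m;g')$ be cycles, with $k\geq4$. Let $e\geq1$, and let $\chi_1,\ldots,\chi_m$ be non-trivial characters $x\mapsto x^{q_j}$, $q_j\in\Z^k$, of $(\C^*)^k$. Suppose that
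\begin{equation}\label{identity}
\tr\big(T_{A_1}(x_1^e)\cdots T_{A_k}(x_k^e)g\big)=\tr\big(T_{A'_1}(\chi_1(x))\cdots T_{A'_m}(\chi_m(x))g'\big)
\end{equation}
for all $x$. Then there is an $h\in PSL(2,\C)$ with $hgh^{-1}=\pm g'^{\pm1}$ such that, ignoring orientations, each $hA_i$ is the image of some $A'_j$ under a power of $g'$.
\end{theorem}

\pf {\bf Step 1: Each $\chi_j$ involves one variable.} Give $x_i$ the weight $\xi_i$, for a generic $\xi\in\R^k$. By (\ref{tracesum}), each side of (\ref{identity}) has a unique term of largest weight. Comparing weights gives
$$e\sum_i|\xi_i|=\sum_j|\langle q_j,\xi\rangle|,$$
and by continuity this holds for all $\xi$. The right side fails to be differentiable at every point of $q_j^\perp$, so $q_j^\perp$ is a coordinate hyperplane. After reversing some of the $A_j'$ we have $\chi_j=x_{\pi(j)}^{r_j}$ with $r_j>0$. Moreover $\sum_{\pi(j)=i}r_j=e$ for each $i$.

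\medskip
\noindent{\bf Step 2: The variables occur in order.} Let $I$ be $\{i\}$ or $\{i,i+1\}$, with indices modulo $k$. Consider the coefficient of $\prod_{l\in I}x_l^e$ in (\ref{identity}).

On the left it is irreducible by lemma \ref{irreducible}, since at least two variables remain. On the right it is obtained by setting $\epsilon_j=1$ for $j\in\pi^{-1}(I)$. It is therefore a non-zero constant times a product, with one factor for each maximal cyclic interval in the complement of $\pi^{-1}(I)$ in $\Z/m$. No factor is a unit, because its terms with all signs positive and with all signs negative do not cancel. So the complement is a single interval.

Hence each $\pi^{-1}(i)$ is a cyclic interval, and it is adjacent to $\pi^{-1}(i+1)$. We may rotate the second cycle, using
$$\tr(T_{A'_1}\cdots T_{A'_m}g')=\tr(T_{A'_2}\cdots T_{A'_m}T_{g'A'_1}g').$$
We may also reverse it and replace $g'$ by its inverse, using $\tr M=\tr M^{-1}$. After these moves the right side of (\ref{identity}) is $\tr(W_1(x_1)\cdots W_k(x_k)g')$, where $W_i$ is the product of the factors with $\pi(j)=i$. Let $A_i''$ be the geodesic of the first factor of $W_i$.

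\medskip
\noindent{\bf Step 3: $W_i(x)=T_{A''_i}(x^e)$.} By rotating we may assume that $i=2$. The right side is then $\tr(W_2(x_2)M)$, where $M=W_3\cdots W_kg'W_1$. In $M$, take the highest or lowest coefficient in $x_3$, the highest or lowest coefficient in $x_1$, and the highest coefficient in the other variables. By the cycle condition this gives four matrices of rank one. They realize all combinations of two distinct images and two distinct kernels, so they form a basis of the $2\times2$ matrices.

By (\ref{identity}), the trace of $W_2(x)$ against each of them is a linear combination of $x^e$ and $x^{-e}$. Thus
$$W_2(x)=x^eP+x^{-e}Q$$
for constant matrices $P,Q$, and $P+Q=W_2(1)$ is the identity. As $P$ and $Q$ are the highest and lowest coefficients of $W_2$, their images lie in the forward and backward lines of $A''_2$. So they are the projections onto these lines, as required.

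\medskip
\noindent{\bf Step 4: The conjugacy.} Let $E_i,B_i$ be the matrices attached to $(A_1,\ldots,A_k;g)$, and let $E'_i,B'_i$ be those attached to $(A''_1,\ldots,A''_k;g')$. Comparing coefficients in (\ref{tracesum}), the ratios $f_i(\epsilon,\epsilon')=B'_i(\epsilon,\epsilon')/B_i(\epsilon,\epsilon')$ satisfy
$$\prod_{i=1}^kf_i(\epsilon_i,\epsilon_{i+1})=1\quad\mbox{for all }\epsilon\in\{\pm1\}^k.$$
Varying only $\epsilon_i$ and $\epsilon_{i+1}$ shows that $f_i(\epsilon,\epsilon')=\alpha_i(\epsilon)\beta_i(\epsilon')$ for some functions $\alpha_i,\beta_i$. Varying only $\epsilon_i$ then shows that $\beta_{i-1}\alpha_i$ is constant.

Put $S_i=\operatorname{diag}(\alpha_i(1),\alpha_i(-1))$ and $S_{k+1}=S_1$. Then $B_i'$ is a scalar multiple of $S_iB_iS_{i+1}^{-1}$. So the matrices $E'_iS_iE_i^{-1}$, for $1\leq i\leq k+1$, all define the same M\"obius map $h$. It takes $A_i$ to $A_i''$. Comparing $i=1$ with $i=k+1$ gives $h=g'hg^{-1}$ in $PSL(2,\C)$.
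\eproof

\section{Commensurability and rigidity}

We need three published results.

\begin{theorem}[Laurent, \cite{Lau84}]\label{laurent}
Let $V\subset(\C^*)^n$ be a closed subvariety and let $\Xi\subset(\C^*)^n$ be a finitely generated subgroup. Then $V\cap\Xi$ is a finite union of sets $z(T\cap\Xi)$, where $z\in\Xi$, $T$ is a subtorus, and $zT\subset V$.
\end{theorem}

\begin{theorem}[Dal'bo, Otal, Peign\'e, \cite{DOP00}]\label{exponent}
Let $H_1\subset H_2$ be convex cocompact groups with different limit sets. Then the critical exponent of $H_1$ is strictly smaller than that of $H_2$.
\end{theorem}

\begin{theorem}[Jordan; Jehne \cite{Jeh77}, Saxl \cite{Sax88}]\label{saxl}
Let $U$ be a subgroup of index at most two in a finite group $Q$. If the $Q$-conjugates of a subgroup $U'\subset U$ cover $U$, then $U'=U$.
\end{theorem}

In theorem \ref{saxl}, the case of index one is elementary. The case of index two is the group-theoretic form of the statement that a quadratic extension is alone in its Kronecker class. It depends on the classification of finite simple groups. We need it only when every boundary component of $N_X$ has genus two.

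\begin{theorem}\label{matching}
Let $(H,H')$ be $(\Gamma,\Gamma')$ or $(\Gamma',\Gamma)$, and let $H_0\gamma_0$ be a good coset in $H$. Then there is an $h\in PSL(2,\C)$ such that $h^{-1}H'h$ contains $\gamma_0$ and a subgroup of finite index in $H$.
\end{theorem}

\pf By theorem \ref{gap}, after taking a power, there is a non-trivial $a\in H_0$ with $D(a)=0$. Put $\lambda=\lambda(a)$. List the distinct axes of the conjugates of $a$ in $H$ as $A_1,A_2,\ldots$, oriented so that $a_i=T_{A_i}(\lambda)$ is a conjugate of $a$. Each $a_i$ lies in $H_0$.

Let ${\cal C}\subset H'$ be given by theorem \ref{bounded}, and let $\cal A'$ be the set of axes of the $H'$-conjugates of its elements. Fix $k\geq4$ with $A_k\neq\gamma_0A_1$. This excludes at most one value of $k$, and $(A_1,\ldots,A_k;\gamma_0)$ is a cycle.

\medskip
\noindent{\bf Step 1: A family of bounded defect.} For $n\in\Z^k$ put
$$\gamma(n)=a_1^{n_1}\cdots a_k^{n_k}\gamma_0\in H_0\gamma_0.$$
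Consider the orthant of those $n$ for which every $n_i$ is at least a large constant. There the term of (\ref{tracesum}) with all signs positive dominates, so
$$\ell(\gamma(n))=\ell(a)\sum n_i+O(1).$$
The triangle inequality gives $\ell(\sigma\gamma(n))\leq\ell(\sigma a)\sum n_i+O(1)$. Hence $D(\gamma(n))$ is bounded on the orthant.

An element with algebraic trace has defect $(C-1)\ell$. So, after shrinking the orthant, $\tr\gamma(n)\notin\Alg$, and therefore $\overline{\tr\gamma(n)}\notin K$. By lemma \ref{goodtrace}, a partner of $\gamma(n)$ in $H'$ has trace $\pm\tr\gamma(n)$.

These partners have bounded defect. We apply theorem \ref{bounded} to them and move the generators to the right end of each product. We obtain finitely many tuples $(c_1,\ldots,c_m;g')$, with $g'\in\pm H'$ and each $c_j$ conjugate in $H'$ to an element of $\cal C$, such that every $n$ in the orthant satisfies
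\begin{equation}\label{exponential}
\tr(a_1^{n_1}\cdots a_k^{n_k}\gamma_0)=\tr(c_1^{n'_1}\cdots c_m^{n'_m}g')
\end{equation}
for one of the tuples and some $n'\in\Z^m$.

\medskip
\noindent{\bf Step 2: An identity of polynomials.} For each tuple write $c_j=T_{A'_j}(\lambda_j)$. Apply theorem \ref{laurent} to the group $\Xi=\langle\lambda\rangle^k\times\prod_j\langle\lambda_j\rangle$ and the variety
$$V=\Big\{(x,y):\tr\big(T_{A_1}(x_1)\cdots T_{A_k}(x_k)\gamma_0\big)=\tr\big(T_{A'_1}(y_1)\cdots T_{A'_m}(y_m)g'\big)\Big\}.$$
Each set $z(T\cap\Xi)$ projects to a coset of a subgroup of $\langle\lambda\rangle^k\cong\Z^k$. By (\ref{exponential}), these finitely many cosets cover the orthant.

Choose $q\geq1$ such that $q\Z^k$ lies in each of the subgroups of finite index that occur. The cosets of infinite index lie in finitely many affine hyperplanes, so they cannot cover the part of $q\Z^k$ in the orthant. Thus some coset of finite index meets $q\Z^k$, and hence contains $0$.

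For this coset we can take $z=(1,\ldots,1,\lambda_1^{n'_1},\ldots,\lambda_m^{n'_m})$, and $T$ projects onto $(\C^*)^k$. So there is a homomorphism $(\C^*)^k\to T$ of the form
$$x\mapsto(x_1^e,\ldots,x_k^e,\chi_1(x),\ldots,\chi_m(x)),\qquad e\geq1.$$
Substitute this in the inclusion $zT\subset V$, and move the factors $c_j^{n'_j}$ to the right end. The result is an identity of the form (\ref{identity}) with $g=\gamma_0$, for new geodesics $A'_j\in\cal A'$ and a new $g'\in\pm H'$.

Delete the factors with trivial $\chi_j$, merge cyclically adjacent factors which have the same axis, and repeat. At least two factors remain, since the left side has more than two terms. Distinct members of $\cal A'$ have no common endpoint, so what remains is a cycle. Theorem \ref{polynomial} gives $h_k\in PSL(2,\C)$ with
$$h_k\gamma_0h_k^{-1}\in H'\qquad\mbox{and}\qquad h_kA_1,\ldots,h_kA_k\in\cal A'.$$

\medskip
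\noindent{\bf Step 3: Letting $k\to\infty$.} Let $\cal E$ be the set of $h\in PSL(2,\C)$ with $hA_1,hA_2\in\cal A'$. We claim that $\cal E$ is a finite union of cosets $H'h$.

The family $\cal A'$ is the lift of finitely many closed geodesics, so it is locally finite. After multiplying $h$ on the left by an element of $H'$, the image of a fixed point on $A_1$ lies in a fixed compact set. This leaves finitely many possibilities for the pair $(hA_1,hA_2)$. As $A_1$ and $A_2$ have four distinct endpoints, it leaves finitely many possibilities for $h$. This proves the claim.

Infinitely many $h_k$ therefore lie in one coset $H'h$. Then $h\gamma_0h^{-1}\in H'$, and $hA_i\in\cal A'$ for every $i$. Since $H$ permutes the $A_i$, we have $h\gamma\in\cal E$ for all $\gamma\in H$. So there are only finitely many cosets $H'h\gamma$, which means that $H\cap h^{-1}H'h$ has finite index in $H$.
\eproof

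\begin{corollary}\label{limitsets}
Any $h$ as in theorem \ref{matching} maps the limit set of $H$ onto the limit set of $H'$.
\end{corollary}

\pf By lemma \ref{goodcosets} and theorem \ref{matching}, each of $\Gamma,\Gamma'$ has a subgroup of finite index which is conjugate into the other. So they have the same critical exponent. Now apply theorem \ref{exponent} to the subgroup $hHh^{-1}\cap H'$ of $H'$.
\eproof

Let $\Lambda$ be the limit set of $\Gamma$, let $\Omega$ be its complement, and let $\Gamma_0$ be the stabilizer of $\Lambda$ in $PSL(2,\C)$.

\begin{lemma}\label{index}
The index of $\Gamma$ in $\Gamma_0$ is at most two. It is one unless every component of $\Omega/\Gamma$ has genus two.
\end{lemma}

\pf The group $\Gamma$ has an element with $\tr^2\notin\R$, so it preserves no circle. It is therefore Zariski dense in the real algebraic group $PSL(2,\C)$. The Lie algebra of the closed subgroup $\Gamma_0$ is thus an ideal, and it is zero because $\Lambda$ is not the whole sphere. So $\Gamma_0$ is discrete. It preserves the convex hull of $\Lambda$, on which $\Gamma$ acts cocompactly. Hence $\Gamma_0$ is convex cocompact, possibly with torsion, and the index $e=[\Gamma_0:\Gamma]$ is finite.

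By (\ref{trdeg}) and lemma \ref{generic},
$$\dim T(\Omega/\Gamma_0)\geq d=\dim T(\Omega/\Gamma).$$
If a component $S$ of $\Omega/\Gamma$ covers a component $O$ of $\Omega/\Gamma_0$, then $\dim T(S)\geq\dim T(O)$ and $\dim T(S)\geq3$. So each $O$ is covered by exactly one $S$, with degree $e$, and the two dimensions are equal. If $O$ has genus $g$ and $n$ cone points, then
$$3g-3+n=-\frac32\chi(S)=-\frac{3e}2\chi(O)\geq\frac{3e}2\Big(2g-2+\frac n2\Big),\qquad 3g-3+n\geq3.$$
For $e\geq2$ the first inequality gives $6g+n\leq6$. The second then forces $g=0$ and $n=6$. Thus $e=2$ and $S$ has genus two.
\eproof

\noindent{\bf Proof of main theorem:}
Write $N'=\Hyp/\Gamma'$. We have replaced $\Gamma'$ at most by its mirror image. By corollary \ref{limitsets} we may conjugate $\Gamma'$ so that its limit set is $\Lambda$. Then $\Gamma$ and $\Gamma'$ both have finite index in $\Gamma_0$. Also, every $h$ given by theorem \ref{matching} now lies in $\Gamma_0$.

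Choose a normal subgroup $\Gamma_1$ of finite index in $\Gamma_0$ contained in $\Gamma\cap\Gamma'$. Put
$$Q=\Gamma_0/\Gamma_1,\qquad U=\Gamma/\Gamma_1,\qquad U'=\Gamma'/\Gamma_1.$$
By lemma \ref{goodcosets}, every coset of $\Gamma_1$ in $\Gamma$ or in $\Gamma'$ contains a good coset. So theorem \ref{matching} shows that every element of $U$ is conjugate in $Q$ to an element of $U'$, and conversely.

By lemma \ref{index}, $U$ has index at most two in $Q$, and so is normal. Therefore $U'\subset U$, and the conjugates of $U'$ cover $U$. Theorem \ref{saxl} gives $U'=U$. Thus $\Gamma'=\Gamma$.
\eproof

\section{Resonances}

Let $N$ be a convex cocompact hyperbolic 3-manifold of infinite volume, with Laplacian $\Delta_N$. The resolvent $(\Delta_N-s(2-s))^{-1}$ continues meromorphically from $\operatorname{Re}s>1$ to $\C$. Its poles $s$, with their multiplicities $m_s$, are the {\em resonances} of $N$.

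\medskip
\noindent{\bf Theorem \ref{resonances}}
{\em Let $X\in QC(G)$ be generic. An orientable convex cocompact hyperbolic 3-manifold which has the same resonances as $N_X$, counted with multiplicity, is isometric to $N_X$.}
\medskip

\pf We use the trace formula of Guillarmou and Naud \cite[theorem 1.1]{GN06}. As distributions on $t>0$,
$$\sum_sm_se^{(s-1)t}=\sum_\gamma\sum_{n\geq1}\frac{\ell(\gamma)e^{-n\ell(\gamma)}}{|1-\lambda(\gamma)^{-2n}|^2}\,\delta(t-n\ell(\gamma))+f(t),$$
where $\gamma$ runs over the primitive closed geodesics. The term $f$ is the sum of a multiple of $\cosh(t/2)/\sinh^3(t/2)$ and a series in $e^{-t}$ with polynomially bounded coefficients. So $f$ is smooth on $t>0$.

The coefficients of the Dirac masses are positive. Hence the singular support of the left side is exactly $L(N)$. Manifolds with the same resonances therefore have the same length set, and the main theorem applies.
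\eproof

\begin{thebibliography}{99}
\small

\bibitem{Abi77} W. Abikoff, Degenerating families of Riemann surfaces, {\em Ann. of Math.} 105 (1977).

\bibitem{BCK} H. Baik, I. Choi and D. M. Kim, Simple length spectra as moduli for hyperbolic surfaces and rigidity of length identities, {\em Ann. Inst. Fourier}, to appear.

\bibitem{BLS26} L. Battista, N. Le Quellec and J. Souto, A theorem of Wolpert, and some variations, arXiv:2607.12977.

\bibitem{Bri10} M. Bridgeman, Hausdorff dimension and the Weil--Petersson extension to quasifuchsian space, {\em Geom. Topol.} 14 (2010).

\bibitem{BC17} M. Bridgeman and R. Canary, Simple length rigidity for Kleinian surface groups and applications, {\em Comment. Math. Helv.} 92 (2017).

\bibitem{BBES03} J. Brock, K. Bromberg, R. Evans and J. Souto, Tameness on the boundary and Ahlfors' measure conjecture, {\em Publ. Math. IH\'ES} 98 (2003).

\bibitem{BGP00} R. Brooks, R. Gornet and P. Perry, Isoscattering Schottky manifolds, {\em Geom. Funct. Anal.} 10 (2000).

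\bibitem{BM82} R. Brooks and J. P. Matelski, Collars in Kleinian groups, {\em Duke Math. J.} 49 (1982).

\bibitem{CHLR08} T. Chinburg, E. Hamilton, D. Long and A. Reid, Geodesics and commensurability classes of arithmetic hyperbolic 3-manifolds, {\em Duke Math. J.} 145 (2008).

\bibitem{CRRZ22} P. Corvaja, A. Rapinchuk, J. Ren and U. Zannier, Non-virtually abelian anisotropic linear groups are not boundedly generated, {\em Invent. Math.} 227 (2022).

\bibitem{CK16} G. Courtois and I. Kim, Isospectral finiteness on convex cocompact hyperbolic 3-manifolds, arXiv:1612.04594.

\bibitem{Cul86} M. Culler, Lifting representations to covering groups, {\em Adv. Math.} 59 (1986).

\bibitem{DOP00} F. Dal'bo, J.-P. Otal and M. Peign\'e, S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis, {\em Israel J. Math.} 118 (2000).

\bibitem{GN06} C. Guillarmou and F. Naud, Wave 0-trace and length spectrum on convex co-compact hyperbolic manifolds, {\em Comm. Anal. Geom.} 14 (2006).

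\bibitem{Jeh77} W. Jehne, Kronecker classes of algebraic number fields, {\em J. Number Theory} 9 (1977).

\bibitem{Kap01} M. Kapovich, {\em Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.

\bibitem{Lau84} M. Laurent, \'Equations diophantiennes exponentielles, {\em Invent. Math.} 78 (1984).

\bibitem{LMNR07} C. Leininger, D. B. McReynolds, W. Neumann and A. Reid, Length and eigenvalue equivalence, {\em Int. Math. Res. Not.} (2007).

\bibitem{LR98} D. Long and A. Reid, Simple quotients of hyperbolic 3-manifold groups, {\em Proc. Amer. Math. Soc.} 126 (1998).

\bibitem{Mar74} A. Marden, The geometry of finitely generated Kleinian groups, {\em Ann. of Math.} 99 (1974).

\bibitem{McM99} C. McMullen, Hausdorff dimension and conformal dynamics I: strong convergence of Kleinian groups, {\em J. Differential Geom.} 51 (1999).

\bibitem{MS13} M. Mj and C. Series, Limits of limit sets I, {\em Geom. Dedicata} 167 (2013).

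\bibitem{Ohs98} K. Ohshika, Geometrically finite Kleinian groups and parabolic elements, {\em Proc. Edinburgh Math. Soc.} 41 (1998).

\bibitem{PR09} G. Prasad and A. Rapinchuk, Weakly commensurable arithmetic groups and isospectral locally symmetric spaces, {\em Publ. Math. IH\'ES} 109 (2009).

\bibitem{Sax88} J. Saxl, On a question of W. Jehne concerning covering subgroups of groups and Kronecker classes of fields, {\em J. London Math. Soc.} 38 (1988).

\bibitem{Sun85} T. Sunada, Riemannian coverings and isospectral manifolds, {\em Ann. of Math.} 121 (1985).

\bibitem{Thu86} W. Thurston, Minimal stretch maps between hyperbolic surfaces, arXiv:math/9801039.

\bibitem{Vig80} M.-F. Vign\'eras, Vari\'et\'es riemanniennes isospectrales et non isom\'etriques, {\em Ann. of Math.} 112 (1980).

\bibitem{Wol79} S. Wolpert, The length spectra as moduli for compact Riemann surfaces, {\em Ann. of Math.} 109 (1979).

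\end{thebibliography}

\end{document}
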